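\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\de}{\mathop{}\!\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A trace formula for random matching]
{An exact trace formula for Euclidean random matching, and the
logarithmic law in 2D for general costs}
\author{Claude}
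\date{Autonomous unpublished manuscript}

\begin{abstract}
Caracciolo et al.\ predicted the expected cost of the quadratic random
matching problem by writing it as the trace of a Green function. This
trace diverges and has to be cut off by hand. We show that the
prediction has an exact counterpart. For every $N$, in every
dimension, for non-constant densities and for every twisted cost, the
increment of the expected cost per pair, multiplied by $N(N-1)$, is
the expected trace of the Green function of an electrical network: the
Laguerre diagram of $N$ sample points with Dirichlet masses.

We then find the asymptotics of this trace in two dimensions. Let the
first sample have a continuous positive density on a convex domain,
let the second have an arbitrary compactly supported law, and let the
cost be $C^2$, twisted in both variables and non-degenerate. Then the
expected matching cost exceeds $N$ times the optimal transport cost by
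$(\cA/4\pi+o(1))\log N$, where $\cA$ is the area of the optimal map in
the metric defined by the cost. No regularity of the optimal map is
assumed.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ and $\nu$ be compactly supported probability measures, and
let a continuous function $c(x,y)$ give the price of pairing $x$ with
$y$. Draw $x_1,\dots,x_N$ from $\mu$ and $y_1,\dots,y_N$ from $\nu$,
all independently. The cost of the optimal matching is
$$C_N=\min_\pi\sum_{i=1}^N c(x_i,y_{\pi_i}),$$
where $\pi$ runs over the permutations of $\{1,\dots,N\}$. The mean
cost per pair $e_N=\E[C_N]/N$ converges to the optimal transport cost
$$W(\mu,\nu)=\min\Big\{\int c\de\gamma:\ \gamma
\text{ has marginals }\mu,\nu\Big\},$$
and the problem is to understand the difference.

Take first $c=|x-y|^2$ and $\mu=\nu=\rho\de x$ on a planar domain
$\Lambda$. For the uniform square, $\E[C_N]$ has order $\log N$
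\cite{AKT}. By linearizing the Monge-Amp\`ere equation, Caracciolo et
al.\ \cite{CLPS,CS} arrived at
\begin{equation}\label{eq:ansatz}
\E[C_N]\approx\Tr L^{-1},\qquad
L=-\frac1{2\rho}\nabla\cdot(\rho\nabla\,\cdot\,).
\end{equation}
The trace is infinite, and one discards the wavelengths below
$N^{-1/2}$. For constant density this gives $\log N/2\pi$ per unit
area, which was proved in \cite{AST,AG}. Benedetto and Caglioti
\cite{BC} observed that the divergence in \eqref{eq:ansatz} does not
depend on $\rho$. They conjectured that
$\E[C_N]\sim|\Lambda|\log N/2\pi$ for all regular positive densities,
and proved the upper bound on the square. The conjecture was settled in
\cite{AGT}. After the bound on the remainder in \cite{GHO}, Xu
\cite{Xu} recently obtained the expansion up to $o(1)$. His result
also covers $\mu\ne\nu$ and general costs, provided that the optimal
map is a smooth diffeomorphism.

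We address two questions which these works leave open. The first is
whether the cost of a finite sample really is the trace of a Green
function, and what the cut-off stands for. The second is whether the
logarithmic law depends on the smoothness of the optimal map. This is a
severe assumption: even for smooth densities the map may be
discontinuous, when the support of $\nu$ is not convex \cite{Caf} or
when the cost violates the Ma-Trudinger-Wang condition \cite{Lo}.
Without it, the general planar estimate available in \cite{HSM,MNW} is
$\E[C_N]-NW(\mu,\nu)=O(\sqrt N)$.

\vskip.3cm
In Section \ref{sec:results} we define a random finite-volume operator
$L_N$ on $N$ cells, and we state our two results. Theorem
\ref{th:exact} is the identity
\begin{equation}\label{eq:main}
\frac{\E[C_N]}N=W(\mu,\nu)+\sum_{k>N}\frac{\E[\Tr L_k^{-1}]}{k(k-1)},
\end{equation}
valid for every $N$ and in every dimension. Theorem \ref{th:plane}
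gives the asymptotics of $\E[\Tr L_N^{-1}]$, and hence of $\E[C_N]$,
in the plane, for general costs and arbitrary $\nu$.

In Section \ref{sec:exact} we prove \eqref{eq:main}. The starting
point is an averaging identity of Xu \cite{Xu}, which turns the
matching problem into a semi-discrete transport problem with random
masses. Sections \ref{sec:below} and \ref{sec:above} contain the
estimates from below and from above. They use the Dirichlet and Thomson
principles for the network. Both principles give bounds that are linear
in the Hessian of the Kantorovich potential, so weak convergence of
this Hessian is all we need. This is why no regularity is required.

\vskip.3cm
We mention some cases which we do not treat asymptotically. For
$\mu=\nu$ and $c=|x-y|^p$ with $p\ne2$, the planar cost has a different
order, and its constant on the torus was found in \cite{AGGT}. For the
uniform cube in dimension $d\ge3$, $N^{p/d}e_N$ has a limit \cite{GT}.
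Formula \eqref{eq:main} holds for the costs $|x-y|^p$ whenever $p>1$.

\section{An exact formula and its asymptotics}\label{sec:results}

Let $\Lambda\subset\R^d$ be open, bounded and connected, and let
$\mu=\rho\de x$ be a probability measure on $\Lambda$. Let $\nu$ be a
probability measure on a compact metric space $Y$. The cost is
continuous on $\bar U\times Y$, where $U$ is a bounded open
neighborhood of $\bar\Lambda$. It is \emph{twisted} if it is $C^1$ in
$x$ and $y\mapsto\nabla_xc(x,y)$ is injective for every
$x\in\bar\Lambda$. For $N\ge2$ we set
\begin{equation}\label{eq:tau}
\tau_N=N(N-1)(e_{N-1}-e_N),\quad\text{so that}\quad
e_N=W(\mu,\nu)+\sum_{k>N}\frac{\tau_k}{k(k-1)}.
\end{equation}

Let $w=(w_1,\dots,w_N)$ be uniformly distributed on the simplex of
probability vectors, independently of the points, and put
$$X^w=\sum_jw_j\delta_{x_j},\qquad Y^w=\sum_jw_j\delta_{y_j},\qquad
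c_j=c(\cdot,y_j).$$
For $v\in\R^N$, the Laguerre cell $V_j$ is the set of $x\in\Lambda$ at
which $\min_k(c_k(x)-v_k)$ is attained only for $k=j$. The interface
$\Gamma_{ij}$ is the set where it is attained exactly for
$k\in\{i,j\}$. We choose $v$ so that $\mu(V_j)=w_j$ for all $j$; the
cells then describe the optimal transport from $\mu$ to $Y^w$. With
$\de s$ the surface measure, define
\begin{equation}\label{eq:L}
\kappa_{ij}=\int_{\Gamma_{ij}}
\frac{\rho\de s}{|\nabla c_i-\nabla c_j|},\qquad
(L_Nh)_i=\frac1{w_i}\sum_{j\ne i}\kappa_{ij}(h_i-h_j).
\end{equation}
We denote by $\Tr L_N^{-1}$ the sum of the reciprocals of the non-zero
eigenvalues of $L_N$. For $h\in\R^N$, and for $a\in\R^N$ with zero
sum, let
\begin{equation}\label{eq:ER}
\cE(h)=\sum_{i<j}\kappa_{ij}(h_i-h_j)^2,\qquad
\cR(a)=\sup_h\,\{2a\cdot h-\cE(h)\}.
\end{equation}
If $\one_j$ is the $j$-th basis vector, $\cR(\one_i-\one_j)$ is the
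effective resistance between $i$ and $j$ in the network with
conductances $\kappa_{ij}$. When the network is connected, expansion in
eigenfunctions gives
\begin{equation}\label{eq:trace}
\Tr L_N^{-1}=\sum_{i<j}w_iw_j\,\cR(\one_i-\one_j)
=\sum_jw_j\,\cR(\one_j-w).
\end{equation}

\begin{theorem}\label{th:exact}
Let $\rho$ be Borel, bounded and positive on $\Lambda$, let $c$ be
twisted, and let $\nu$ have no atoms. Then, almost surely, $v$ is
unique up to a constant and the network is connected. For every
$N\ge2$,
$$\tau_N=\E[\Tr L_N^{-1}].$$
In particular \eqref{eq:main} holds for every $N\ge1$.
\end{theorem}

\begin{remark}
For $c=|x-y|^2$ we have
$\kappa_{ij}=\frac1{2|y_i-y_j|}\int_{\Gamma_{ij}}\rho\de s$. Thus $L_N$
is the two-point finite-volume discretization of the operator in
\eqref{eq:ansatz}, and the cut-off is provided by the Laguerre mesh.

As a check, let $\mu=\nu$ be uniform on $[0,1]$. The network is a path
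and $\cR(\one_i-\one_j)=2|y_i-y_j|$. Since $\E[w_iw_j]=1/(N(N+1))$, we
get $\tau_N=\frac{N-1}{3(N+1)}$, and \eqref{eq:main} returns the known
value $e_N=\frac1{3(N+1)}$.
\end{remark}

In the plane we make the following assumption.
\begin{itemize}
\item[(P)] $\Lambda\subset U\subset\R^2$ are convex, $\rho$ is
continuous and positive on $\bar\Lambda$, and $\nabla_xc$,
$\nabla_x^2c$ are continuous on $\bar U\times Y$.
\end{itemize}
We always take Kantorovich potentials of the form
$u(x)=\min_y\{c(x,y)-v(y)\}$ for $x\in U$. Under (P) they are Lipschitz
and semiconcave, with constants depending only on $c$. If $c$ is also
twisted, the optimal plan from $\mu$ to $\nu$ is unique and is given by
a map $T$. The potential is then unique on $\Lambda$ up to a constant,
and $\nabla u(x)=\nabla_xc(x,T(x))$ wherever $u$ is differentiable (see
\cite{Sa,Vi}). By Alexandrov's theorem we can define, almost
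everywhere,
\begin{equation}\label{eq:area}
H(x)=\nabla_x^2c(x,T(x))-\nabla^2u(x)\ge0,\qquad
\cA=\int_\Lambda\sqrt{\det H}\de x.
\end{equation}

\begin{theorem}\label{th:plane}
Assume \emph{(P)}, and let $\nu$ be any probability measure on $Y$.
\begin{enumerate}
\item There is a constant $C$, independent of $\nu$, such that for all
$N\ge2$
$$0\le\tau_N\le C\log N,\qquad
0\le\E[C_N]-NW(\mu,\nu)\le C\log N.$$
\item Suppose moreover that $Y\subset\R^2$ and that $c$ is $C^2$ in a
neighborhood of $\bar\Lambda\times Y$. Suppose that $c$ is twisted,
that $x\mapsto\nabla_yc(x,y)$ is injective on $\bar\Lambda$ for every
$y\in Y$, and that $\det\nabla^2_{xy}c\ne0$. Then
\begin{equation}\label{eq:law}
\lim_{N\to\infty}\frac{\tau_N}{\log N}
=\lim_{N\to\infty}\frac{\E[C_N]-NW(\mu,\nu)}{\log N}=\frac{\cA}{4\pi}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
For $\mu=\nu$ and $c=|x-y|^2$ we have $H=2I$, and we recover the
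coefficient $|\Lambda|/2\pi$ of \cite{BC,AGT}. For smooth data and
smooth $T$, the second limit in \eqref{eq:law} is the leading term in
\cite{Xu}. The first limit concerns the increments of $e_N$. It does
not follow from the expansion in \cite{Xu}, even for the uniform
square. On the other hand, we do not obtain the constant term.
\end{remark}

\begin{remark}
We shall see that $H=-\nabla^2_{xy}c\,\nabla T$ almost everywhere.
Hence, up to normalization, $\cA$ is the area of the graph of $T$ in
the metric of Kim and McCann \cite{KM}. The jumps of $T$ do not
contribute. By the area formula, $\cA=0$ exactly when $\nu$ is
singular. The form $\sqrt{\det H}\de x$ is invariant under changes of
the variable $x$. So the theorem also holds if a $C^2$ diffeomorphism,
defined near $\bar\Lambda$, maps $\Lambda$ onto a convex set.
\end{remark}

\begin{remark}
Part (2) applies to the squared distance of the hyperbolic plane, and
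to $|x-y|^p$ with $p>1$ when $Y\cap\bar\Lambda=\emptyset$. The proof
uses $\det\nabla^2_{xy}c\ne0$ only at the points $(x,T(x))$ with
$\det H(x)>0$, up to a null set of $x$. Therefore \eqref{eq:law} holds
for $|x-y|^p$ with $p>2$ and no condition on the supports. Indeed
$\nabla u=0$ on the set $\{T(x)=x\}$, so $H=0$ almost everywhere on
it.
\end{remark}

\section{Proof of the exact formula}\label{sec:exact}

\subsection{Dirichlet masses}

The next lemma is the averaging identity of Xu \cite{Xu}. For
completeness we include a short proof. For related uses of spanning
trees in the assignment problem see \cite{CSS,Mo}.

\begin{lemma}[Xu]\label{lem:xu}
For any continuous cost and any two probability measures on compact
metric spaces, $e_N=\E\,W(\mu,Y^w)=\E\,W(X^w,\nu)$.
\end{lemma}

\begin{proof}
By symmetry it is enough to prove the first equality, with the $y_j$
fixed. Both sides depend only on the law of the row
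$\xi=(c_j(x))_j\in\R^N$. They change little if we add a small
independent Gaussian vector to $\xi$, and we do so.

Let $m_j(v)$ be the probability that $\xi_k-v_k$ is smallest for $k=j$.
For $i\ne j$, the number $\kappa_{ij}(v)=-\partial m_i/\partial v_j>0$
is the density of $\xi_i-\xi_j$ at $v_i-v_j$, on the event that
$\xi_i-v_i<\xi_k-v_k$ for all $k\ne i,j$. The map $m$ is the gradient
of a convex function, and it is a diffeomorphism from $\{v_N=0\}$ onto
the open simplex. By the matrix-tree theorem its Jacobian is the sum,
over the spanning trees on $\{1,\dots,N\}$, of the product of the
$\kappa_{ij}$ over the edges.

Take $N-1$ independent rows $\xi^r$, and an ordered list of edges
$\{i_r,j_r\}$ forming a spanning tree. The equations
$v_{i_r}-v_{j_r}=\xi^r_{i_r}-\xi^r_{j_r}$ determine $v$, through a
linear map of determinant $\pm1$. Consider the event that, for each
$r$, $\min_k(\xi^r_k-v_k)$ is attained exactly at $i_r$ and $j_r$. On
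this event $v$ has density $\prod_r\kappa_{i_rj_r}(v)$.

On the same event, orient the tree away from a vertex $j$. This assigns
the rows to the columns other than $j$, each row to one of its
minimizers. The assignment is thus optimal, and its cost is a constant
minus $v_j$. Hence $v$ is determined by the rows, and the events of
different lists are disjoint. On their union $v$ has density $(N-1)!$
times the Jacobian of $m$. So the union has probability one, and $m(v)$
is uniform on the simplex.

Now add an $N$-th row $\xi$. The optimal matching gives it the column
that minimizes $\xi_j-v_j$. This rule is an optimal transport to the
masses $m(v)$. So the expected cost paid by the last row is
$\E\,W(\mu,Y^w)$. By exchangeability of the rows it is also $e_N$.
\end{proof}

The following identity is a form of the recursion for
Bernstein-Durrmeyer operators (compare \cite{BSX}). We write
$\Phi''[a]$ for the second derivative in the direction $a$.

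\begin{lemma}\label{lem:trap}
Let $\Phi$ be continuous on the simplex. Assume that it is $C^2$ up to
the boundary, or that it is convex with locally integrable
distributional Hessian in the interior. If $w^{(j)}$ is uniform on the
face $\{w_j=0\}$, then
$$\E\sum_{i<j}w_iw_j\,\Phi''(w)[\one_i-\one_j]
=(N-1)\sum_j\big(\E\,\Phi(w^{(j)})-\E\,\Phi(w)\big).$$
\end{lemma}

\begin{proof}
Fix $i<j$ and all the other coordinates. Let $\phi(t)$ be the value of
$\Phi$ at $w_i=t$, $w_j=s-t$. On almost every such segment, integration
by parts gives
$$\int_0^st(s-t)\phi''(t)\de t=s\phi(0)+s\phi(s)-2\int_0^s\phi(t)\de t.$$
(For a continuous convex $\phi$, $t(s-t)\phi'(t)$ vanishes at both
ends.) The uniform densities on the simplex and on a face are $(N-1)!$
and $(N-2)!$. Integrating in the other coordinates, we obtain
\begin{multline*}
\E\,w_iw_j\Phi''(w)[\one_i-\one_j]\\
=(N-1)\E\big[w^{(i)}_j\Phi(w^{(i)})+w^{(j)}_i\Phi(w^{(j)})\big]
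-2\E\,\Phi(w).
\end{multline*}
It remains to sum over $i<j$.
\end{proof}

\subsection{Laguerre cells}

\begin{proof}[Proof of Theorem \ref{th:exact}]
Fix distinct points $y_j$, and consider the continuous convex function
$$\Phi(w)=W(\mu,Y^w)
=\sup_v\Big\{w\cdot v+\int\min_j(c_j-v_j)\de\mu\Big\}.$$
By Lemma \ref{lem:xu}, the right-hand side in Lemma \ref{lem:trap},
averaged over the $y_j$, is $\tau_N$. In view of \eqref{eq:trace}, we
must show that the distributional Hessian of $\Phi$ is the quadratic
form $\cR$. For regular data this is well known \cite{KMT}. We check it
under our assumptions.

Let $m_j(v)=\mu(V_j)$. Since $\nabla(c_i-c_j)$ does not vanish on
$\bar\Lambda$, ties are negligible and the $\kappa_{ij}(v)$ are bounded.
The coarea formula gives
$$m_i(v+t\one_j)-m_i(v)=-\int_0^t\kappa_{ij}(v+t'\one_j)\de t',
\qquad i\ne j.$$
As $\sum_im_i=1$, the map $m$ is Lipschitz, and almost everywhere
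$\nabla m$ is the matrix of $\cE$.

We claim that the network is connected for almost every $v$ such that
all $m_j(v)>0$. For a non-empty proper subset $S$ of the indices, let
$$g=\min_{i\in S}(c_i-v_i)-\min_{j\notin S}(c_j-v_j).$$
The function $t\mapsto\mu(g<t)=\sum_{i\in S}m_i(v+t\one_S)$ is
Lipschitz. Suppose that its derivative vanishes on a set
$Z\subset[\inf g,\sup g]$ of positive measure. Then $g^{-1}(Z)$ is
negligible, so the locally Lipschitz function
$x\mapsto|Z\cap(-\infty,g(x))|$ has zero gradient almost everywhere. It
is not constant, which contradicts the connectedness of $\Lambda$. By
Fubini's theorem, $\cE(\one_S)>0$ for almost every $v$ with all
$m_j(v)>0$. This proves the claim.

Now set $v_N=0$ and drop the last coordinate of $w$ and $m$. For $w$ in
the open simplex, the solutions of $m(v)=w$ are the subgradients of
$\Phi$ at $w$. So for almost every $w$ there is exactly one, namely
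$\nabla\Phi(w)$. It avoids any given null set, because $m$ is
Lipschitz. If $f$ is a test function on the open simplex, $f\circ m$
has compact support. The area formula and the identity
$\operatorname{div}\operatorname{cof}\nabla m=0$ give
\begin{align*}
\int\partial_i\Phi\,\partial_jf\de w
&=\int v_i\sum_k(\operatorname{cof}\nabla m)_{jk}\,
\partial_k(f\circ m)\de v\\
&=-\int(\operatorname{cof}\nabla m)_{ji}\,f\circ m\de v
=-\int\big((\nabla m)^{-1}\big)_{ij}\,f\de w.
\end{align*}
In the last step we used the claim, which says that $\det\nabla m>0$
almost everywhere on the support of $f\circ m$. Thus the Hessian of
$\Phi$ is $(\nabla m)^{-1}$, which is the matrix of $\cR$.
\end{proof}

\subsection{Soft cells}

From now on we assume (P). To estimate $\tau_N$ we use an entropic
version of the network, which needs no twist and allows repeated
points. Given $y_1,\dots,y_n$, masses $w_j$ and $\eps>0$, let
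$$u_v=-\eps\log\sum_je^{(v_j-c_j)/\eps},\qquad
W_\eps(\mu,Y^w)=\sup_v\Big\{w\cdot v+\int u_v\de\mu\Big\}.$$
Then $0\le W-W_\eps\le\eps\log n$. If all $w_j>0$ the maximizer $v$ is
unique up to a constant. The functions $p_j=e^{(u_v+v_j-c_j)/\eps}$
then satisfy $\sum_jp_j=1$ and $\int p_j\de\mu=w_j$, and they replace
the indicators of the cells.

Define $L_{n,\eps}$, $\cE$ and $\cR$ as in
\eqref{eq:L}--\eqref{eq:ER}, but with
$\kappa_{ij}=\eps^{-1}\int p_ip_j\de\mu$. Thus
$\cE(h)=\eps^{-1}\int\Var_{p(x)}(h)\de\mu$, and $-\cE$ is the Hessian
of the functional being maximized. By the implicit function theorem
$W_\eps$ is smooth. Its second derivative is $\cR(a)$ when $w$ moves in
the direction $a$. When $\mu$ moves in the direction of a signed
measure $\xi$ of mass zero, its first derivative is $\int u_v\de\xi$
and its second derivative is $\cR(\int p\de\xi)$.

As a function of $w$, $W_\eps$ is convex, bounded and lower
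semicontinuous on a polytope, hence continuous. On the face $w_j=0$ it
equals the same functional without $y_j$. So Lemmas \ref{lem:xu} and
\ref{lem:trap} give, for arbitrary $\nu$,
\begin{equation}\label{eq:soft}
\big|\tau_N-\E[\Tr L_{N,\eps}^{-1}]\big|\le N^2\eps\log N.
\end{equation}

All our estimates go through the non-negative matrix
\begin{equation}\label{eq:M}
M=\frac1\eps\sum_{i<j}p_ip_j(\nabla c_i-\nabla c_j)^{\otimes2}
=\sum_jp_j\nabla^2c_j-\nabla^2u_v.
\end{equation}
This is the usual covariance formula for the Hessian of an entropic
potential (see e.g.\ \cite{CP}). It follows from
$\nabla u_v=\sum_jp_j\nabla c_j$ and
$\eps\nabla p_j=p_j(\nabla u_v-\nabla c_j)$. By the divergence theorem
$\int_\Lambda\tr M\le C$, with $C$ depending only on $c$ and $\Lambda$.

We say that a vector field $F$ on $\Lambda$ \emph{carries} $\xi$ if
$\int f\de\xi=\int F\cdot\nabla f\de x$ for all
$f\in C^1(\bar\Lambda)$. Thomson's principle takes the following form.

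\begin{lemma}\label{lem:thomson}
If $F$ is bounded and carries $\xi$, then
$$\cR\Big(\int p\de\xi\Big)\le\int_\Lambda\frac{F\cdot MF}\rho\de x.$$
\end{lemma}

\begin{proof}
For any $h$ we have
$$h\cdot\int p\de\xi=\int F\cdot\nabla(h\cdot p)\de x
=-\frac1\eps\int\Cov_{p(x)}(h_j,F\cdot\nabla c_j)\de x.$$
By the Cauchy-Schwarz inequality, the square of this is at most
$\cE(h)\int F\cdot MF/\rho$.
\end{proof}

Suppose that $c$ is twisted, and let $u$ and $T$ be the potential and
the map for $(\mu,\nu)$. Consider the matrix-valued measure
$\cH=\nabla_x^2c(x,T(x))\de x-\nabla^2u$ on $\Lambda$, where
$\nabla^2u$ is the distributional Hessian. Its absolutely continuous
part is $H\de x$. For a function $f$ on $\bar\Lambda$ put
$$G_f(x,y)=c(x,y)-f(x)-\min_{\bar\Lambda}\big(c(\cdot,y)-f\big)\ge0.$$
Since $v_j\le c_j-u_v$ everywhere, we have
\begin{equation}\label{eq:gap}
p_j(x)\le\exp\big(-G_{u_v}(x,y_j)/\eps\big).
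\end{equation}
We write $B:M=\tr(BM)$, and $\mathbf n$ for the normal to
$\partial\Lambda$.

\begin{lemma}\label{lem:stab}
Let $c$ be twisted. Consider a sequence of soft problems in which the
source densities converge uniformly to $\rho$, the targets converge
weakly to $\nu$, and $\eps\log n\to0$. Then, after adding constants,
$u_v\to u$ uniformly on $\bar\Lambda$. Moreover, for every continuous
field $B$ of non-negative symmetric matrices on $\bar\Lambda$,
$$\limsup\int_\Lambda B:M\de x\le\int_\Lambda B:\de\cH
+C_0\int_{\partial\Lambda}\mathbf n\cdot B\mathbf n\de s,$$
where $C_0=2\sup|\nabla_xc|$.
\end{lemma}

\begin{proof}
The functions $u_v$ are uniformly Lipschitz and semiconcave on $U$.
Along a subsequence they converge uniformly to some $\tilde u$, and the
measures $M\de x$ converge locally weakly on $U$. By \eqref{eq:gap},
for every $x\in\bar\Lambda$,
\begin{equation}\label{eq:ent}
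\sum_jp_j(x)G_{u_v}(x,y_j)\le-\eps\sum_jp_j\log p_j\le\eps\log n\to0.
\end{equation}
Hence any limit of the plans defined by the $p_j$ is a coupling of
$\mu$ and $\nu$ concentrated on $\{G_{\tilde u}=0\}$. So $\tilde u$ is
a Kantorovich potential, and we may assume that $\tilde u=u$ on
$\bar\Lambda$.

If $u$ is differentiable at $x\in\Lambda$, the twist condition shows
that $G_u(x,y)=0$ only for $y=T(x)$. By \eqref{eq:ent},
$\sum_jp_j(x)\delta_{y_j}\to\delta_{T(x)}$. Then \eqref{eq:M} shows
that the limit of $M\de x$ equals $\cH$ in $\Lambda$. On
$\partial\Lambda$ the limit equals $-\nabla^2\tilde u$, which is given
there by the jump of the $BV$ field $\nabla\tilde u$ \cite{AFP}. Being
symmetric, it has the form $\beta\,\mathbf n\otimes\mathbf n\de s$,
with $|\beta|\le C_0$. We conclude by upper semicontinuity on the
compact set $\bar\Lambda$.
\end{proof}

\section{Estimate from below}\label{sec:below}

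\begin{proposition}\label{prop:below}
Under the assumptions of Theorem \ref{th:plane}(2),
$$\liminf_{N\to\infty}\frac{\tau_N}{\log N}\ge\frac{\cA}{4\pi}.$$
\end{proposition}

The idea is to test \eqref{eq:ER} with a logarithmic potential centered
at each $y_j$. We cannot control the energy of one such potential, but
the average of the energies is bounded by an integral of $M$.

\begin{proof}
Take $\eps=N^{-3}$. By \eqref{eq:soft}, and since the trace is
non-negative, it suffices to bound $\Tr L_{N,\eps}^{-1}$ from below with
probability tending to one. We write $y_j=T(x_j')$, where the $x_j'$
are independent with law $\mu$.

\emph{Choice of the points.}
The map $T$ is continuous on the set where $u$ is differentiable. By
Alexandrov's theorem $\nabla u$ is differentiable almost everywhere on
this set. From $\nabla u=\nabla_xc(x,T)$ and $\det\nabla^2_{xy}c\ne0$,
it follows that $T$ is differentiable at the same points, with
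$\nabla^2_{xy}c\,\nabla T=-H$. By the area formula \cite[3.1.8 and
3.2.3]{Fe}, the image under $T$ of the restriction of $\mu$ to
$\{\det H>0\}$ is absolutely continuous.

Hence, for almost every $x$ with $\det H(x)>0$, the locally Lipschitz
function $y\mapsto\min_{\bar\Lambda}(c(\cdot,y)-u)$ is differentiable
at $T(x)$. Since $\nabla_yc(\cdot,T(x))$ is injective, we then have
\begin{equation}\label{eq:unique}
G_u(x',T(x))>0\qquad\text{for all }x'\in\bar\Lambda\setminus\{x\}.
\end{equation}
In particular $T$ is injective on the set of these points. By Lusin's
theorem, this set contains a compact $S^*$ on which $H$ is continuous,
which is not charged by the singular part of $\cH$, and such that
$\int_{S^*}\sqrt{\det H}$ is as close to $\cA$ as we wish.

Cut $S^*$ into compact pieces with a square grid, and discard those of
measure zero. In a piece $S$ choose a point $x_0$, let
$\rho_0=\rho(x_0)$ and $H_0=H(x_0)$, and put
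$$\zeta(y)=H_0^{-1/2}\,\nabla^2_{xy}c(x_0,T(x_0))\,y,\qquad
g_0=\rho_0/\sqrt{\det H_0}.$$
Fix a small $\eta>0$. If the grid is fine enough, for each piece there
are open neighborhoods $O\Subset\Lambda$ of $S$ and $O'$ of $T(S)$ such
that:
\begin{enumerate}
\item[(a)] the image of $\mu|_S$ under $\zeta\circ T$ has density at
most $(1+\eta)g_0$;
\item[(b)] $|\rho/\rho_0-1|\le\eta$ on $O$, and
$H_0^{-1}:\cH(\bar O)\le2(1+\eta)|S|$;
\item[(c)] for $x\in O$ and $y,y'\in O'$,
$$|\zeta(y)-\zeta(y')|^2\le(1+\eta)
\big|H_0^{-1/2}(\nabla_xc(x,y)-\nabla_xc(x,y'))\big|^2.$$
\end{enumerate}

\emph{The test functions.}
Fix $0<\delta<1/4$, and let $a=N^{-1/2+\delta}$, $b=N^{-\delta}$ and
$\Theta=\log(b/a)$. Define
$$f(z)=\Big(\log\frac b{\max(|z|,a)}\Big)_+,\qquad
\zeta_j=\zeta(y_j),\qquad h^j_i=f(\zeta_i-\zeta_j).$$
Let $J=\{j:x_j'\in S\}$ and $\lambda=\sum_{j\in J}w_j\delta_{\zeta_j}$.
Tile the plane with squares of side $N^{-1/2+\delta/2}$. The $w_j$ are
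independent exponential variables divided by their sum. So (a) and
Bernstein's inequality show that, with probability tending to one, the
$\lambda$-mass of every square is at most $(1+2\eta)g_0$ times its area.

The squares are much smaller than $a$, and
$\int(e\cdot\nabla f)^2=\pi\Theta$ for every unit vector $e$.
Therefore, for large $N$ and uniformly in $z'$ and $e$,
\begin{equation}\label{eq:lam}
\int\big(e\cdot\nabla f(z'-z)\big)^2\lambda(\de z)
\le(1+3\eta)\pi g_0\Theta,\qquad\lambda(B_b(z'))\le Cb^2.
\end{equation}
The second bound gives $\sum_{j\in J}w_j\,w\cdot h^j\le C\Theta b^2$.
Also $h^j_j=\Theta$, and $\sum_{j\in J}w_j\to\mu(S)$ in probability.
Thus
\begin{equation}\label{eq:lin}
\sum_{j\in J}w_j\,(\one_j-w)\cdot h^j\ge(1-2\eta)\rho_0|S|\Theta.
\end{equation}

\emph{The energy.}
We have
\begin{gather*}
\sum_{j\in J}w_j\cE(h^j)=\frac1\eps\sum_{i<k}I_{ik}\int p_ip_k\de\mu,\\
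I_{ik}=\int\big(f(\zeta_i-z)-f(\zeta_k-z)\big)^2\lambda(\de z).
\end{gather*}
If $I_{ik}\ne0$, one of the two points, say $y_i$, is within $Cb$ of
$T(S)$. Lemma \ref{lem:stab} applies in probability, because
$Y^w\to\nu$. Together with \eqref{eq:unique}, compactness and
\eqref{eq:gap}, it gives $p_i\le e^{-\alpha/\eps}$ outside $O$, for some
fixed $\alpha>0$. So the integrals outside $O$ contribute $o(1)$ in
total.

For $x\in O$ and large $N$ we claim that
$$I_{ik}\le(1+5\eta)\pi g_0\Theta\,
\big|H_0^{-1/2}(\nabla c_i(x)-\nabla c_k(x))\big|^2.$$
If $y_k\in O'$, integrate $\nabla f$ along the segment from $\zeta_i$
to $\zeta_k$, and use Jensen's inequality, \eqref{eq:lam} and (c). If
$y_k\notin O'$, then $|\nabla c_i-\nabla c_k|$ is bounded below by the
twist condition, while $I_{ik}\le C\Theta^2b^2\to0$. This proves the
claim. By \eqref{eq:M}, Lemma \ref{lem:stab} and (b), with probability
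tending to one,
\begin{equation}\label{eq:en}
\begin{aligned}
\sum_{j\in J}w_j\cE(h^j)
&\le(1+O(\eta))\pi g_0\rho_0\Theta\int_OH_0^{-1}:M\de x+o(1)\\
&\le(1+O(\eta))\,2\pi g_0\rho_0|S|\Theta.
\end{aligned}
\end{equation}

Now test $\cR(\one_j-w)$ with $h^j/(2\pi g_0)$. From \eqref{eq:lin}
and \eqref{eq:en},
$$\sum_{j\in J}w_j\cR(\one_j-w)
\ge(1-O(\eta))\frac\Theta{2\pi}|S|\sqrt{\det H_0}.$$
The sets $J$ of different pieces are almost surely disjoint, so we can
add these bounds in \eqref{eq:trace}. Since
$\Theta=(\frac12-2\delta)\log N$, the proposition follows by letting
$\delta$, $\eta$ and the mesh tend to zero, and then enlarging $S^*$.
\end{proof}

\section{Estimate from above}\label{sec:above}

We first prove a bound of the right order, in a form that can be
rescaled. Then, as in \cite{BC,AGT}, we divide $\Lambda$ into small
sets and treat separately the transport within them and between them.
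This gives the sharp bound for $e_N$. A convexity argument finally
transfers it to $\tau_N$.

If $\lambda$ is a probability measure with bounded density $g$ on a
convex set containing $z$, the radial field
\begin{equation}\label{eq:radial}
F^\lambda_z(z+te)=\frac et\int_t^\infty g(z+t'e)\,t'\de t',
\qquad|e|=1,\ t>0,
\end{equation}
vanishes outside this set and carries $\lambda-\delta_z$.

\begin{lemma}\label{lem:rough}
Let $Q\subset\bar\Lambda$ be convex with $\diam Q\le2\ell$, and let
$\lambda$ be a probability measure on $Q$ with density between
$1/(K\ell^2)$ and $K/\ell^2$. For any $\nu$, put
$$\omega=\ell^2+\ell\diam\{\nabla_xc(x,y):x\in Q,\ y\in\supp\nu\}.$$
Then, with $C$ depending only on $c$ and $K$, the matching problem for
$(\lambda,\nu)$ satisfies
$$0\le\tau_N\le C\omega\log N,\qquad
0\le e_N-W(\lambda,\nu)\le C\omega\frac{\log(N+1)}N.$$
\end{lemma}

\begin{proof}
Consider the soft problem with source $\lambda$. The vector
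$\nabla u_v$ lies in the convex hull of the set which defines $\omega$.
So \eqref{eq:M} and the divergence theorem give
$\int_Q\tr M\le C\omega$.

Let $\lambda_j=p_j\lambda/w_j$, and split
$$\one_j-w=a^j+\int p\de(\lambda_j-\lambda),\qquad
a^j=\one_j-\int p\de\lambda_j.$$
The vector $a^j$ is $\eps/w_j$ times the $j$-th column of the matrix of
$\cE$. Hence $\cR(a^j)=\eps^2\cE(\one_j)/w_j^2\le\eps/w_j$. The field
$F_j=\int F^\lambda_z\,\lambda_j(\de z)$ carries $\lambda-\lambda_j$,
and $|F_z^\lambda(x)|\le C/|x-z|$. Split this integral at
$|x-z|=\sigma\ell$, with $\sigma<1$. For the far part use Jensen's
inequality and $\sum_jw_j\lambda_j=\lambda$; for the near part use
$\lambda_j\le\lambda/w_j$. We get
$$\sum_jw_j|F_j(x)|^2\le\frac C{\ell^2}
\Big(\log\frac2\sigma+\sigma^2\sum_j\frac1{w_j}\Big).$$
Choose $\sigma^2=\min_jw_j/N$. By \eqref{eq:trace} and Lemma
\ref{lem:thomson},
$$\Tr L_{N,\eps}^{-1}\le2N\eps+C\omega\log\frac N{\min_jw_j}.$$
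Since $\mathbb P(\min_jw_j\le t)\le N^2t$, the logarithm has mean
$O(\log N)$. Letting $\eps\to0$ in \eqref{eq:soft} we obtain the bounds
on $\tau_N$, and those on $e_N$ follow from \eqref{eq:tau}.
\end{proof}

For small $\ell$, take a maximal $\ell$-separated set $\{z_Q\}$ in
$\bar\Lambda$, and let the sets $Q$ be its Voronoi cells in
$\bar\Lambda$. They are convex, $Q\subset\bar B_\ell(z_Q)$, and
$q_Q=\mu(Q)$ is comparable to $\ell^2$. We put
$$\mu_Q=\mu|_Q/q_Q,\qquad P_Q=X^w(Q).$$

\begin{lemma}\label{lem:osc}
For a function $f=\min_y\{c(\cdot,y)-v(y)\}$ on $U$, with
superdifferential $\partial f$, let
$\omega_Q(f)=\ell^2+\ell\diam\partial f(\bar Q)$. Then
$\sum_Q\omega_Q(f)\le C$, uniformly in $f$ and in small $\ell$.
\end{lemma}

\begin{proof}
The function $\varphi=C|x|^2-f$ is convex and uniformly Lipschitz on
$U$. Fix $Q$ and subtract an affine function, so that
$\varphi\ge0=\varphi(z_Q)$. Let $\bar\varphi(t)$ be the mean of
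$\varphi$ on $\partial B_t(z_Q)$. Convexity and subharmonicity give
$$\ell\diam\partial\varphi(\bar Q)\le2\sup_{B_{2\ell}(z_Q)}\varphi
\le C\bar\varphi(3\ell)\le C\ell\,\bar\varphi'(3\ell)
\le C\Delta\varphi(B_{4\ell}(z_Q)).$$
These balls have bounded overlap, and lie in a fixed compact subset of
$U$, on which the measure $\Delta\varphi$ has bounded mass.
\end{proof}

\subsection*{Estimate of the transport between the cells}

Let $k_Q(z,x)$ be the kernel of the orthogonal projection of
$L^2(\mu_Q)$ onto the affine functions. It is uniformly bounded,
because $Q$ contains a disc of radius comparable to $\ell$. We smear
the point $z\in Q$ into a signed measure $\psi_z\mu$ in one of two
ways, each with its own parameter $\eta$:
\begin{itemize}
\item[(I)] $\psi_z=\one_Q/q_Q$, and $\eta=1/\log N$;
\item[(II)] $\psi_z=2k_Q(z,\cdot)\one_Q/q_Q-1$, and $\eta=1/4$.
\end{itemize}
Case (II) will only be needed to pass from $e_N$ to $\tau_N$. In both
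cases $\psi_z(x)$ has $\mu$-mean one in each variable. We take
$$\ell^2=K_0\frac{\log N}{\eta^2N},\qquad\psi=\sum_jw_j\psi_{x_j},$$
where $K_0$ is a large constant.

On the space of functions which are affine on each cell, choose a
smooth cut-off $\chi$, as a product over the cells. We require that
$\chi(\psi)=0$ if $\|\psi-1\|_\infty\ge\eta$, and $\chi(\psi)=1$ if
$\|\psi-1\|_\infty\le\alpha\eta$, for a small constant $\alpha>0$. Let
$\cG$ be the event that $\|\psi-1\|_\infty<\alpha\eta$ and
$P_Q\le(1+\eta)q_Q$ for all $Q$.

Keeping the partition fixed, we can define $\psi$ and $\cG$ for a
sample of any size $k\ge N$. Apply Bernstein's inequality to $P_Q$ and
to the coefficients of $\psi$ in each cell. For $K_0$ large it gives
\begin{equation}\label{eq:bad}
\mathbb P(\cG^c)\le C\ell^{-2}e^{-k\ell^2\eta^2/C}\le CN^{-4}.
\end{equation}

\begin{lemma}\label{lem:coarse}
For a sample of size $N$,
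$$\limsup_{N\to\infty}\frac N{\log N}
\Big(\E\big[\one_{\cG}W(\psi\mu,\nu)\big]-W(\mu,\nu)\Big)$$
is finite in case \emph{(II)}. In case \emph{(I)}, if $c$ is twisted,
it is at most $\cA/4\pi$.
\end{lemma}

\begin{proof}
Choose a finitely supported $\nu'$, with $n$ atoms, and $\eps>0$, both
depending on $N$. We require that $\nu'\to\nu$, that
$\eps\log n\to0$, and that $\Psi(\psi)=W_\eps(\psi\mu,\nu')$ is
uniformly within $N^{-2}$ of $W(\psi\mu,\nu)$.

Let $a_k$ be the mean of $(\chi\Psi)(\psi)$ for a sample of size $k$.
Then $a_k\to\Psi(1)$ as $k\to\infty$, and
$a_N=\E[\one_\cG W(\psi\mu,\nu)]+O(N^{-2})$. Lemma \ref{lem:trap} gives
\begin{equation}\label{eq:ak}
k(k-1)(a_{k-1}-a_k)
=\E\sum_{i<j}w_iw_j\,(\chi\Psi)''[\psi_{x_i}-\psi_{x_j}].
\end{equation}

Let $F_z$ be any family of fields carrying $\mu-\delta_z$, with
$|F_z(x)|\le C/|x-z|$; for instance $F_z=F^\mu_z$. For $z\in Q$, let
$\bar F_z=\int F_{z'}\,\mu_Q(\de z')$ in case (I), and
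$\bar F_z=2\int k_Q(z,z')F_{z'}\,\mu_Q(\de z')$ in case (II). Then
$\bar F_z$ carries $(1-\psi_z)\mu$, and
$|\bar F_z(x)|\le C/(|x-z|+\ell)$.

On the support of $\chi$, the first derivative of $\Psi$ in the
direction $\psi_{x_i}-\psi_{x_j}$ is bounded, and by Lemma
\ref{lem:thomson} the second is $O(\ell^{-2})$. This direction involves
two cells and has size $O(\ell^{-2})$. So the sum in \eqref{eq:ak} is
always $O(\ell^{-4}\eta^{-2})=O(N^2)$, and by \eqref{eq:bad} the event
$\cG^c$ contributes $o(1)$.

On $\cG$ the sum is a variance for the non-negative form $\Psi''$. By
Lemma \ref{lem:thomson} it is at most
\begin{equation}\label{eq:Sigma}
\sum_jw_j\Psi''[\psi_{x_j}-1]
\le\frac1{1-\eta}\int_\Lambda\frac{\Sigma:M}\rho\de x,\qquad
\Sigma=\sum_jw_j\bar F_{x_j}^{\otimes2}.
\end{equation}
Since $P_Q\le(1+\eta)q_Q$, we have $|\Sigma|\le C\log(1/\ell)$. So
\eqref{eq:Sigma} is $O(\log N)$, uniformly in $k$. As
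$\sum_{k>N}\frac1{k(k-1)}=\frac1N$, case (II) is proved.

In case (I) we choose better fields. Let $B$ be a continuous field of
positive symmetric matrices on $\bar\Lambda$ with $\det B=1$, and let
$0<r<1$. Put
$$\Omega_z=\{x\in\bar\Lambda:(x-z)\cdot B(z)^{-1}(x-z)\le r^2\},
\qquad\theta_r(z)=\frac{|\Omega_z|}{\pi r^2}.$$
The function $\theta_r$ is continuous, and bounded below uniformly in
$r$. If $\sigma_z$ is the uniform probability measure on $\Omega_z$, we
take
$$F_z=F_z^{\sigma_z}+\int F^\mu_{z'}\,\sigma_z(\de z').$$
For fixed $r$ the second term is bounded. By \eqref{eq:radial}, the
first term at $z+te$ is parallel to $e$, with length at most
$\big(2\pi t\,\theta_r(z)\,e\cdot B(z)^{-1}e\big)^{-1}$. Moreover
$$\int_{|e|=1}\frac{e\otimes e}{(e\cdot B^{-1}e)^2}\de s=\pi B.$$
The cells within distance $\ell$ of $x$ contribute $O(1)$ to
$\Sigma(x)$, and for the other cells we use Jensen's inequality. Since
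$\rho$, $B$ and $\theta_r$ are uniformly continuous, we obtain,
uniformly in $x$ and in the sense of symmetric matrices,
\begin{align*}
\Sigma(x)&\le(1+\eta)\int_{|z-x|>\ell}F_z(x)^{\otimes2}\mu(\de z)+O(1)\\
&\le\frac{\rho(x)B(x)}{\theta_r(x)^2}\,\frac{\log N}{8\pi}+o(\log N).
\end{align*}

We insert this in \eqref{eq:Sigma}. Lemma \ref{lem:stab} applies
uniformly in $k$ and on $\cG$, because $\eta\to0$. After $N\to\infty$
we let $r\to0$. Then $\theta_r\to1$ in $\Lambda$, and $\theta_r\to1/2$
almost everywhere on $\partial\Lambda$. So the upper limit in the
statement is at most
$$\frac1{8\pi}\int_{\bar\Lambda}B:\de\cH',\qquad
\cH'=\cH+4C_0\,\mathbf n\otimes\mathbf n\de s|_{\partial\Lambda}.$$

It remains to optimize in $B$. Write $\cH'=\hat H\,m$, where
$m=\tr\cH'$. Alberti's theorem \cite{Al} states that the singular part
of the derivative of a $BV$ map has a density of rank one with respect
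to its variation. Applied to $\nabla u$, it gives $\det\hat H=0$ on the
singular part of $m$ in $\Lambda$. The same clearly holds on
$\partial\Lambda$. Hence $\int\sqrt{\det\hat H}\de m=\cA$. For
$\beta>0$, the measurable field
$$B=\sqrt{\det(\hat H+\beta I)}\,(\hat H+\beta I)^{-1}$$
has determinant one, and $B:\hat H\le2\sqrt{\det(\hat H+\beta I)}$. Its
logarithm is bounded and traceless, so it is the $m$-almost everywhere
limit of uniformly bounded continuous traceless symmetric fields.
Letting $\beta\to0$, we see that the infimum of $\int B:\de\cH'$ over
continuous $B$ is at most $2\cA$.
\end{proof}

\subsection*{Estimate of the transport within the cells}

Let $c$ be twisted. We use case (I), in which
$\psi\mu=\sum_QP_Q\mu_Q$. Splitting an optimal plan for
$(\psi\mu,\nu)$ according to the cells, we get
$$\nu=\sum_QP_Q\nu_Q,\qquad W(\psi\mu,\nu)=\sum_QP_QW(\mu_Q,\nu_Q).$$
Let $f$ be a potential for this plan. For each $y\in\supp\nu_Q$ there
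is $x\in\bar Q$ such that $\nabla_xc(x,y)\in\partial f(x)$. So the
number $\omega$ of Lemma \ref{lem:rough} for the pair $(\mu_Q,\nu_Q)$
is at most $C\omega_Q(f)$.

Condition on the masses $P_Q$ and on the cell containing each $x_j$,
and let $n_Q$ be the number of points in $Q$. These points are then
independent with law $\mu_Q$, and their normalized masses are uniform
on the simplex. By convexity of $W$ and Lemmas \ref{lem:xu} and
\ref{lem:rough}, the conditional mean of $W(X^w,\nu)$ is at most
$$W(\psi\mu,\nu)
+C\sum_{Q:\,n_Q>0}P_Q\,\omega_Q(f)\frac{\log(n_Q+1)}{n_Q}.$$
With probability $1-O(N^{-4})$, $\cG$ holds and $n_Q\ge Nq_Q/2$ for all
$Q$. By Lemma \ref{lem:osc} the last sum is then $O(\log\log N/N)$.
Lemmas \ref{lem:xu} and \ref{lem:coarse} therefore give
\begin{equation}\label{eq:upper}
\limsup_{N\to\infty}\frac N{\log N}\big(e_N-W(\mu,\nu)\big)
\le\frac\cA{4\pi}.
\end{equation}

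\subsection*{Estimate of the potential at a new point}

Let $u_N$ be a Kantorovich potential for $(X^w,\nu)$, chosen
measurably. We show that
\begin{equation}\label{eq:new}
\E\int u_N\de(X^w-\mu)\le C\frac{\log N}N.
\end{equation}
We use case (II), and put $\tilde X=(\psi+1)\mu/2$. In each cell,
$\tilde X$ and $X^w$ give the same integral to affine functions, and
have total variation at most $CP_Q$. On $Q$, the potential is within
$2\omega_Q(u_N)$ of an affine function. By Lemma \ref{lem:osc}, on
$\cG$ we have $|\int u_N\de(X^w-\tilde X)|\le C\ell^2$.

On $\cG$, $\psi\mu=2\tilde X-\mu$ is a probability measure, so duality
gives
\begin{align*}
W(\psi\mu,\nu)-W(X^w,\nu)&\ge\int u_N\de(2\tilde X-\mu-X^w)\\
&\ge\int u_N\de(X^w-\mu)-C\ell^2.
\end{align*}
Here $\ell^2=O(\log N/N)$ and $\E\,W(X^w,\nu)\ge W(\mu,\nu)$. Thus
\eqref{eq:new} follows from Lemma \ref{lem:coarse} and \eqref{eq:bad}.

\vskip.3cm
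\begin{proof}[Proof of Theorem \ref{th:plane}]
Part (1) is Lemma \ref{lem:rough} with $Q=\Lambda$. For part (2), write
$W=W(\mu,\nu)$ and $V=\cA/4\pi$. Proposition \ref{prop:below},
\eqref{eq:tau} and \eqref{eq:upper} give
\begin{equation}\label{eq:eN}
e_N-W=(V+o(1))\frac{\log N}N,
\end{equation}
which is the second limit in \eqref{eq:law}. It remains to prove that
$\limsup\tau_N/\log N\le V$.

Let $X'$ be distributed as $X^w$ with $N-1$ points, and let $x$ be an
independent point with law $\mu$. The function
$$\phi(t)=\E\,W\big(t\delta_x+(1-t)X',\nu\big)$$
is convex and Lipschitz on $[0,1]$. By duality and \eqref{eq:new},
$\phi'(t)\ge\phi'(0^+)\ge-C\log N/N$. Lemma \ref{lem:xu} gives
$e_{N-1}=\phi(0)$ and $e_N=\E\,\phi(w_1)$, where $w_1$ has density
$(N-1)(1-t)^{N-2}$.

Put $Z_j=u_N(x_j)-\int u_N\de X^w$. Since a potential is a subgradient
of $W(\cdot,\nu)$, we have $\E[Z_j\mid w_j=t]=(1-t)\phi'(t)$ for almost
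every $t$. Consequently
\begin{equation}\label{eq:Z}
\begin{gathered}
\E[Z_j\mid w_j]\ge-C\frac{\log N}N,\\
\E\,Z_j=(N-1)\int_0^1(1-t)^{N-1}\phi'(t)\de t=-\frac{\tau_N}N.
\end{gathered}
\end{equation}

Fix $0<\delta<1$. We lower all the masses by $\sigma=\delta/N$ and
renormalize:
$$s=\sum_j(w_j-\sigma)_+,\qquad w_j'=\frac{(w_j-\sigma)_+}s,\qquad
I=\{j:w_j>\sigma\}.$$
Since $\sum_jw_jZ_j=0$, duality gives
\begin{align*}
s\big(W(X^{w'},\nu)-W(X^w,\nu)\big)&\ge\sum_j(w_j-\sigma)_+Z_j\\
&=-\sigma\sum_jZ_j+\sum_j(\sigma-w_j)_+Z_j.
\end{align*}
We have $\E(\sigma-w_j)_+\le N\sigma^2/2$. So by \eqref{eq:Z} the
right-hand side has mean at least $(\delta\tau_N-C\delta^2\log N)/N$.

Conditionally on $I$ and on $(w_j)_{j\notin I}$, the number $s$ is
fixed and $(w_j')_{j\in I}$ is uniform on the simplex. So the left-hand
side has mean
$$\E\big[s\,(e_{|I|}-W)\big]-\E\big[s\,b(w)\big],\qquad
b(w)=\E[W(X^w,\nu)\mid w]-W.$$
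The function $b$ is bounded, it is non-negative by Jensen's inequality,
and its mean is $e_N-W$. Both $s$ and $|I|/N$ converge to
$e^{-\delta}$, and any fixed deviation has exponentially small
probability. By \eqref{eq:eN}, the mean of the left-hand side is
therefore $((1-e^{-\delta})V+o(1))\log N/N$. Comparing the two sides,
$$\limsup_{N\to\infty}\frac{\tau_N}{\log N}\le V+C\delta,$$
and we let $\delta\to0$.
\end{proof}

\end{document}
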